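\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\hcal}{\mathcal H}
\newcommand{\bcal}{\mathcal B}
\newcommand{\ccal}{\mathcal C}
\newcommand{\fcal}{\mathcal F}
\newcommand{\jcal}{\mathcal J}
\newcommand{\mcal}{\mathcal M}
\newcommand{\Hk}{H^0(M,L^k)}
\newcommand{\avg}{\frac1v\int}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lemma}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\numberwithin{equation}{section}

\begin{document}
\title[Second order convergence of Bergman geodesics]{Second order convergence of Bergman geodesics on polarized K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak geodesic between two K\"ahler metrics on a polarized manifold is the uniform limit of Bergman geodesics. Convergence of second derivatives was proved by Song--Zelditch and by Feng for invariant metrics on toric and Abelian varieties, where the geodesic is smooth. In general the geodesic is neither $C^2$ nor nondegenerate. We prove that, on every polarized manifold and for all smooth endpoints, the first and second space-time derivatives converge in measure with respect to the volume form of the geodesic, at every interior time. The volume forms converge in total variation, and the Mabuchi K-energy converges as well.
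\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be an ample line bundle over a compact complex manifold $M$ of dimension $m$. Every element of the space $\hcal$ of K\"ahler potentials in $c_1(L)$ is a smooth limit of Bergman metrics, which form finite dimensional symmetric spaces $\bcal_k$ \cite{T,Z}. Donaldson, Arezzo--Tian and Phong--Sturm asked how well the geodesics of $\bcal_k$ approximate those of $\hcal$. Phong--Sturm \cite{PS} proved that the potentials converge, and Berndtsson \cite{B2} that they converge uniformly. Distances and initial velocities converge as well \cite{CS,B3,DLR,Fi}. For the initial value problem with analytic data, see \cite{DZ}.

The metrics, their volume forms and the K-energy depend on two derivatives of the potential. Song--Zelditch \cite{SoZ} obtained $C^2$ convergence for toric metrics, and Rubinstein--Zelditch \cite{RZ} extended this to harmonic maps. Feng \cite{F} obtained $C^\infty$ convergence and a complete expansion for invariant metrics on principally polarized Abelian varieties. In these cases the Legendre transform produces a smooth geodesic, and a single basis of sections is orthogonal for all the metrics along it.

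Neither fact survives in general. The geodesic is $C^{1,1}$ \cite{C,CTW}, but its complex Hessian can be discontinuous \cite{LV,DL}. Its metrics can degenerate on open sets \cite{XY}, and its Monge--Amp\`ere leaves can branch over the time variable \cite{GS}. Our aim is to show that second order convergence nevertheless holds outside a set of arbitrarily small volume, with no hypothesis on $M$ or on the geodesic, and that the K-energy passes to the limit.

\section{Background}

\subsection{Geodesics in $\hcal$ and $\bcal_k$}
Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Fix a metric $h_0$ on $L$ with curvature $\omega_0>0$, and put
$$\hcal=\{\psi\in C^\infty(M):\omega_\psi=\omega_0+dd^c\psi>0\},\qquad \mu_\psi=\frac{\omega_\psi^m}{m!},\qquad v=\int_M d\mu_0 .$$
Let $\Sigma=\{0<\re\tau<1\}$. We always write $t=\re\tau$, and $dA$ is area in $\tau$. The geodesic from $\phi_0=0$ to $\phi_1\in\hcal$ is the function $\phi(\tau,x)=\phi_t(x)$ with these boundary values such that
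$$\Omega=\omega_0+dd^c\phi\ge0,\qquad \Omega^{m+1}=0\quad\text{on }\Sigma\times M .$$
It lies in $C^{1,1}([0,1]\times M)$ \cite{CTW} and dominates every subsolution with smaller boundary values. Put $h_t=h_0e^{-\phi_t}$, $\omega_t=\omega_{\phi_t}$ and $\mu_t=\mu_{\phi_t}$.

Let $N_k=\dim\Hk$ and $H_i(s)=\int|s|^2_{h_i^k}d\mu_i$ for $i=0,1$. Choose an $H_0$-orthonormal, $H_1$-orthogonal basis $s_j$, with $H_1(s_j)=e^{-2\lambda_j}$. Then $|\lambda_j|\le Ck$. The geodesic $H_t$ in $\bcal_k$ is the inner product for which the sections $s_j(\tau)=e^{\lambda_j\tau}s_j$ are orthonormal. The Bergman geodesic and its density are
$$\phi_k(t,x)=\frac1k\log\Big(k^{-m}\sum_j|s_j(t)|^2_{h_0^k}(x)\Big),\qquad \beta_k=e^{k(\phi_k-\phi)} .$$
We denote the associated forms by $\Omega_k\ge0$, $\omega_{k,t}$ and $\mu_{k,t}$.

For $\psi\in\hcal$ let $\Delta=\tr_{\omega_\psi}dd^c$ and $S=\tr_{\omega_\psi}\Ric\omega_\psi$, where $\Ric\omega_\psi=-dd^c\log\mu_\psi$. If $f$ is smooth and $\sigma_j$ is an orthonormal basis for $\int|s|^2_{h_0^k}e^{-k\psi-f}d\mu_\psi$, then \cite{Z,MM}
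\begin{equation}\label{tyz}
\sum_j|\sigma_j|^2_{h_0^k}e^{-k\psi-f}=k^m+k^{m-1}\big(\tfrac12S+\Delta f\big)+O(k^{m-2})
\end{equation}
in $C^\infty$, uniformly in compact smooth families. In particular $\beta_k=1+O(1/k)$ in $C^\infty(M)$ at $t=0,1$.

\subsection{Energy functionals}
For a smooth closed real $(1,1)$-form $\alpha$, let $E$ and $E^\alpha$ be the functionals that vanish at $0$ and have differentials
$$dE=\avg\dot\psi\,d\mu_\psi,\qquad dE^\alpha=\avg\dot\psi\,\tr_{\omega_\psi}\alpha\,d\mu_\psi .$$
Put $\jcal^\alpha=E^\alpha-\bar\alpha E$, where $\bar\alpha$ is the mean of $\tr_{\omega_\psi}\alpha$. These functionals extend to continuous $\omega_0$-plurisubharmonic functions and are continuous under uniform convergence. The energy $E$ is affine along geodesics and convex along subsolutions. If $\alpha\ge0$, then $\jcal^\alpha$ is convex along geodesics. Aubin's functional $I(\chi,\psi)=\avg(\chi-\psi)(d\mu_\psi-d\mu_\chi)$ satisfies
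\begin{equation}\label{IJ}
\tfrac1{m+1}I(\chi,\psi)\le\jcal^{\omega_\chi}(\psi)-\jcal^{\omega_\chi}(\chi)\le I(\chi,\psi).
\end{equation}
The K-energy is given by Chen's formula, which makes sense for $\phi_t$ (see \cite{BB}):
$$\mcal=\Ent-\jcal^{\Ric\omega_0},\qquad \Ent(\psi)=\avg\log\frac{\mu_\psi}{\mu_0}\,d\mu_\psi .$$

\subsection{Leaves and Jacobi fields}
A \emph{leaf} over an open set $D\subset\Sigma$ is a holomorphic map $\gamma:D\to M$ along whose graph the local weights $\Phi(\tau,y)$ of $h_t$ are harmonic.

Along a leaf, $\partial_y\Phi$ is holomorphic. Indeed, for holomorphic $e(\tau)$ the function $\Phi(\tau,\gamma+\eps e)$ is subharmonic for both signs of $\eps$ and harmonic for $\eps=0$. So $\re(\partial_y\Phi\cdot e)$ is harmonic, and it suffices to take $e$ constant and then linear.

Hence there are \emph{adapted charts}: coordinates $(\tau,z)$ in which the leaf is $\{z=0\}$, together with a frame of $L$ whose weight $\Psi$ satisfies $\Psi(\tau,0)=0$ and $\partial_z\Psi(\tau,0)=0$. We call the leaf \emph{regular} if, locally in $\tau$, the following hold.
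\begin{itemize}
\item $\Psi(\tau,z)=Q(\tau,z)+o(|z|^2)$ uniformly in $\tau$, where $Q(\tau,\cdot)$ is a real quadratic form, smooth in $\tau$, with positive definite Hermitian part.
\item Every point $(\tau,w)$ lies on the graph of a \emph{Jacobi field}, that is, a holomorphic $\zeta(\tau)$ for which $p(\tau)=\partial_zQ(\tau,\zeta(\tau))$ is holomorphic.
\end{itemize}
These notions do not depend on the chart. For Jacobi fields we have
\begin{equation}\label{pair}
Q(\tau,\zeta)=\re(p\cdot\zeta),\qquad p_1\cdot\zeta_2-p_2\cdot\zeta_1=2i\operatorname{Im}\sum Q_{i\bar j}\zeta_2^i\overline{\zeta_1^j}.
\end{equation}
The second expression is holomorphic and imaginary, so it is constant. Thus a Jacobi field is determined by one value, and transport by Jacobi fields is symplectic.

Let $r(t,x)\le\frac12$ be the supremum of the radii $\delta$ such that a regular leaf over the disc $D(t,\delta)\subset\Sigma$ passes through $(t,x)$, with $r=0$ if there is none. The point $(t,x)$ is \emph{regular} if $r>0$. The germ of the leaf is then unique (Lemma \ref{stab}). Continuing it through regular germs gives a connected Riemann surface $\ccal$, the \emph{maximal leaf}, with a local biholomorphism $\tau:\ccal\to\Sigma$ and an injection into $\Sigma\times M$. We allow $\ccal$ to have infinitely many sheets. We say that it has \emph{trivial holonomy} if all its Jacobi fields are single valued.

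\section{Main results}

\subsection{Convergence of geodesics}
\begin{theo}\label{main}
Let $(M,L)$ be any polarized manifold, let $\phi_t$ be the geodesic between any two points of $\hcal$, and fix $t\in(0,1)$. For $\mu_t$-almost every $x$, the function $\phi$ has a second order Taylor expansion at $(t,x)$ in all space-time variables. On $\{t\}\times M$ the sequence $k(\phi_k-\phi)$ is bounded in $\mu_t$-measure, and
$$k^{1/2}\,\nabla(\phi_k-\phi)\to0,\qquad \nabla^2(\phi_k-\phi)\to0\qquad\text{in $\mu_t$-measure},$$
where $\nabla$ is the space-time derivative. Moreover,
$$\lim_{k\to\infty}\int_M\big|\omega_{k,t}^m-\omega_t^m\big|=0 .$$
\end{theo}

Thus the set where $(1-\eps)\omega_t\le\omega_{k,t}\le(1+\eps)\omega_t$ has asymptotically full volume for both metrics.

Since $\omega_{k,t}-\omega_t=k^{-1}dd^c\log\beta_k$, the point is to exclude oscillation of $\beta_k$ at the scale $k^{-1/2}$.

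\begin{lemma}\label{flat}
Fix $t\in(0,1)$. Every sequence $k\to\infty$ has a subsequence along which, for $\mu_t$-almost every $x$, we have $\liminf\beta_k(t,x)>0$ and, in local coordinates,
$$\beta_k(t,x+w/\sqrt k)-\beta_k(t,x)\to0\quad\text{locally uniformly in }w\in\C^m .$$
\end{lemma}

In \cite{F}, translations of the Abelian variety act on the theta functions. A general $M$ has no translations. However, after rescaling around a leaf, sections become elements of a bundle of Fock spaces, and every Jacobi field acts on this bundle holomorphically and unitarily. Two facts turn this symmetry into Lemma \ref{flat}. One is a Cauchy formula on the maximal leaf (Proposition \ref{cauchy}), which bounds every section of the Fock bundle in terms of $\lim\beta_k$. The other is the following Regularity Lemma, which ensures that the singularities of the leaf contribute nothing to that formula.

\begin{lemma}\label{reg}
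For every $t\in(0,1)$ and $\mu_t$-almost every $x$, the point $(t,x)$ is regular and its maximal leaf has trivial holonomy. For every compact interval $K\subset(0,1)$, the set $\{r<\delta\}\subset K\times M$ has outer measure at most $C_K\delta^2$ for $d\mu_t\,dt$.
\end{lemma}

\subsection{Convergence of the K-energy}
The K-energy is only lower semicontinuous under uniform convergence. Along Bergman geodesics there is no loss in the limit.

\begin{theo}\label{energy}
In the setting of Theorem \ref{main}, $\mcal(\phi_k(t))\to\mcal(\phi_t)$ for every $t\in[0,1]$.
\end{theo}

\subsection{The second term}
The next result is the counterpart of the term $k^{-1}\log R_\infty$ in the expansion of \cite{F}.

\begin{theo}\label{second}
Fix $t\in(0,1)$, and let $S\subset M$ be a measurable set of regular points whose maximal leaves are simply connected. There is a finite measurable function $a_1$ on $S$ such that $k(\phi_k-\phi)(t,\cdot)\to a_1$ in $\mu_t$-measure on $S$.
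\end{theo}

\subsection{Final remarks}
Convergence in $C^2([0,1]\times M)$ is impossible in general, by \cite{DL}. On the set where $\omega_t$ degenerates, our results show that $\omega_{k,t}$ carries no volume and no entropy in the limit. We do not determine the limit of the forms themselves on that set.

For Chen's $\eps$-geodesics, almost everywhere convergence of the volume forms was singled out as a difficulty in \cite{CLP}. Li \cite{Li} proved strong subsequential convergence when $\mcal(\phi_t)$ is affine.

Several ideas below come from earlier work. Counting graphs in curves with little ramification is the method of Bedford--Lyubich--Smillie, Dujardin and de Th\'elin; see \cite{Du,dT}. The relation between ramification and the K-energy is in the spirit of \cite{P}, and the convexity of $E$ on $\bcal_k$ is used as in \cite{D2}. For smooth solutions, the symplectic description of the leaves is due to Semmes and Donaldson \cite{D1}, and the subharmonicity of the logarithmic volume along leaves to Bedford--Burns \cite{BeBu}.

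\section{$L^2$ norms along the geodesic}

We use two curvature properties of a geodesic $\psi_t$ with endpoints in $\hcal$.

(P) Let $\varrho_t$ be a smooth family of volume forms with $a\omega_0-dd^c\log\varrho_t\ge0$ on $\Sigma\times M$, and let $k\ge a$. Then the norms $\int|s|^2_{h_0^k}e^{-(k-a)\psi_t}d\varrho_t$ are positively curved \cite{B1,BP}. That is, dual norms of holomorphic families of functionals are subharmonic in $\tau$. Consequently $\log\det$ is concave in $t$.

(N) The norms $\int|s|^2_{h_0^k}e^{-k\psi_t}d\mu_{\psi_t}$ are negatively curved, so $\log\det$ is convex. Indeed, let $\Theta=\omega_0+dd^c\psi$. For holomorphic $s(\tau)$, the $C^{1,1}$ function $f=|s|^2_{h_0^k}e^{-k\psi}$ satisfies $dd^cf\wedge\Theta^m\ge-kf\Theta^{m+1}=0$. Hence $\int f\,d\mu_{\psi_t}$ is subharmonic.

Put $\chi_t=t\phi_1+C_0t(t-1)$ and $\varrho_t=e^{-a\chi_t}\mu_0^{1-t}\mu_1^t$. Fix $C_0$ and then $a$ so large that $a\omega_0-dd^c\log\varrho_t$ is K\"ahler on $\overline\Sigma\times M$. Define
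$$\nu_t=e^{a\phi_t}\varrho_t,\qquad \kappa_t=\mu_t/\nu_t,\qquad G_t(s)=\int|s|^2_{h_t^k}\,d\nu_t .$$
The volume forms $\nu_t$ are Lipschitz in $t$ and equal $\mu_t$ at $t=0,1$. Let $k^mB_k(t,x)$ be the sum of $|\sigma_j|^2_{h_t^k}(x)$ over a $G_t$-orthonormal basis. The following facts are essentially known \cite{B2,Be1,BB}.

\begin{prop}\label{comp}
\begin{enumerate}
\item $\int|s|^2_{h_t^k}d\mu_t\le H_t(s)\le G_t(s)$.
\item $ck^{-m}\le B_k\le\beta_k\le1+C/k$. In particular $\phi_k\to\phi$ uniformly.
\item $|\nabla_x\beta_k|\le C\sqrt k$ and $\omega_{k,t}\le C\beta_k^{-1}\omega_0$.
\item For each $t$, $B_k(t,\cdot)\to\kappa_t$ in $L^1(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
The sections $\sum c_js_j(\tau)$ have constant $H_t$-norm. The functionals $H_t(\cdot,\sum c_js_j(\tau))$ send $s_j$ to $\bar c_je^{-\lambda_j\tau}$, so they are holomorphic and have constant norm too. Now (N), (P) and the maximum principle for bounded subharmonic functions on $\Sigma$ give (1).

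In (2), the first inequality is the Ohsawa--Takegoshi theorem and the second follows from (1). The third holds because $\phi_k$ is a subsolution with boundary values $\phi+O(k^{-2})$.

For (3), choose a frame whose weight is $O(|z|^2)$ at the given point. Apply Cauchy's estimate to the vector $(s_j(t))_j$ on the ball of radius $k^{-1/2}$.

At almost every point the weight can be written $\sum a_i|z_i|^2+o(|z|^2)$. The submean inequality on polydiscs of radius $R/\sqrt k$, followed by $R\to\infty$, gives $\limsup B_k\le\kappa_t$ there. Since $B_k$ is bounded and $\int B_k\,d\nu_t=k^{-m}N_k\to v=\int\kappa_t\,d\nu_t$, we obtain (4).
\end{proof}

\section{Regularity lemma}

\subsection{Compactness of leaves}

\begin{lemma}\label{normal}
For $D'\Subset D\subset\Sigma$ there are $\eps,C>0$ such that every holomorphic $\gamma:D\to M$ whose graph has $\Omega$-area at most $\eps$ satisfies $|\gamma'|\le C$ on $D'$.
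\end{lemma}

\begin{proof}
Otherwise Brody--Zalcman rescaling gives a nonconstant holomorphic $g:\C\to M$ and a time $t$ with $g^*\omega_0+dd^c(\phi_t\circ g)=0$. The bounded superharmonic function $\phi_t\circ g$ is constant, so $g^*\omega_0=0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{stab}
Let $\gamma$ be a regular leaf over a connected $D$. A leaf over $D$ whose graph meets that of $\gamma$ equals $\gamma$. Suppose that $\gamma_i$ are leaves over $D$, that $\rho_i\to0$, and that $(\gamma_i-\gamma)(\tau_1)/\rho_i\to w$. Then $(\gamma_i-\gamma)/\rho_i$ converges locally uniformly to the Jacobi field with value $w$ at $\tau_1$.
\end{lemma}

\begin{proof}
Change the frame to remove the pluriharmonic part of $Q$ at one value of $\tau$. Then $c|z|^2\le\Psi\le C|z|^2$ in a tube over a small disc. Along any leaf in this tube, $\Psi$ is harmonic and nonnegative. The minimum principle gives the first assertion, and Lemma \ref{normal} then gives $\gamma_i\to\gamma$.

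By Harnack's inequality, $(\gamma_i-\gamma)/\rho_i$ is locally bounded. The functions $\rho^{-2}\Psi(\tau,\rho\,\cdot)$ have bounded Hessians, so they converge to $Q(\tau,\cdot)$ in $C^1_{\rm loc}$. Since $\partial_z\Psi$ is holomorphic along $\gamma_i$, every limit is a Jacobi field.
\end{proof}

\subsection{Leaves as limits of random curves}

\begin{prop}\label{leaves}
There is a Radon measure $\mathfrak n$ on $(0,1)$ with the following property. For each disc $D=D(t_1,\delta)\Subset\Sigma$ with real center, there is a measure $\Lambda$ on the leaves over $D$ such that:
\begin{enumerate}
\item for every $\tau\in D$, the image of $\Lambda$ under $\gamma\mapsto\gamma(\tau)$ is at most $\mu_t$;
\item $\int[\operatorname{graph}\gamma]\,d\Lambda\le\Omega^m/m!$;
\item $\Lambda$ has mass at least $v-\delta\,\mathfrak n([t_1-\delta,t_1+\delta])$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $L^k$ very ample. Let $Y\subset\Sigma\times M$ be the common zero set of the $m$ sections $\sum_j\xi_{ij}s_j(\tau)$, where the $\xi_{ij}$ are independent standard complex Gaussians. Let $\operatorname{Jac}$ be their Jacobian in the $M$ directions, a section of $K_M\otimes L^{mk}$ over $Y$.

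By Sard's theorem and a dimension count, $Y$ is almost surely a smooth curve on which $\operatorname{Jac}$ has isolated zeros. So $\pi:Y\to\Sigma$ is a branched cover of degree $m!\,vk^m$, with ramification divisor $R=\{\operatorname{Jac}=0\}$. Also $\mathbb E[Y]=(k\Omega_k)^m$ \cite{SZ}.

Give $L^k$ the metric $|s|^2/\sum|s_j(\tau)|^2$, and give $K_M$ the metric induced by $\mu_0$. The Poincar\'e--Lelong formula on $Y$ reads
$$R=dd^c\log\|\operatorname{Jac}\|^2+mk\Omega_k-\Ric\omega_0 .$$
Conditioned on vanishing at a point, the sections have independent Gaussian differentials with covariance proportional to $\omega_{k,t}$. By the Kac--Rice formula, the expected sum of $\log\|\operatorname{Jac}\|^2$ over $\pi^{-1}(\tau)$ is therefore $m!\,vk^m\Ent(\phi_k(t))$ plus a constant. Pushing forward and taking expectations gives
\begin{equation}\label{ram}
\frac{\mathbb E\,\pi_*R}{m!\,vk^m}=dd^c\Big[\big(\Ent-E^{\Ric\omega_0}+m(m+1)kE\big)(\phi_k(t))\Big].
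\end{equation}

The function $kE(\phi_k(t))$ is convex, with derivative
$$\sum_j2\lambda_j\cdot\avg\frac{|s_j(t)|^2}{\sum_i|s_i(t)|^2}\,d\mu_{k,t}.$$
At $t=0$ and $t=1$, each integral is $k^{-m}(1+O(1/k))$ by \eqref{tyz}. Since $|\lambda_j|\le Ck$, the derivatives at the two ends differ by $O(1)$. So $kE(\phi_k(t))$ is within $O(1)$ of an affine function.

The term $E^{\Ric\omega_0}(\phi_k(t))$ is bounded. The entropy is nonnegative, and it is bounded at $t=0,1$. Thus, after subtracting an affine function, the convex function in \eqref{ram} is bounded below on $[0,1]$ and bounded above at the ends. Its second derivative therefore has locally bounded mass, uniformly in $k$. Pass to a subsequence along which these measures converge, and let $\mathfrak n$ be a large multiple of the limit.

A component of $\pi^{-1}(D)$ of degree $d\ge2$ has at least $d-1\ge d/2$ ramification points, counted with multiplicity. So all but $2\pi_*R(D)$ sheets are graphs over $D$. Let $\Lambda_k$ be the expected counting measure of these graphs, divided by $m!\,k^m$. It satisfies (1) and (2) with $\mu_{k,t}$ and $\Omega_k$, and it satisfies (3) up to $o(1)$.

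The $\Lambda_k$-integral of the $\Omega$-area is at most $\int_{D\times M}\Omega\wedge\Omega_k^m$. This tends to zero, because $\phi_k\to\phi$ uniformly and $\Omega^{m+1}=0$. By Lemma \ref{normal}, the $\Lambda_k$ are tight for locally uniform convergence. Any weak limit is carried by leaves and satisfies (1)--(3).
\end{proof}

\subsection{Almost every leaf is regular}

\begin{prop}\label{aereg}
$\Lambda$-almost every leaf is regular over all of $D$.
\end{prop}

\begin{proof}
Call $\tau$ \emph{typical} for $\gamma$ if $\phi_t$ is twice differentiable at $\gamma(\tau)$ with $\omega_t>0$ there, and $\gamma(\tau)$ is a Lebesgue point of positive density for the measure in Proposition \ref{leaves}(1). By that property and Fubini's theorem, for almost every $\gamma$ almost every $\tau$ is typical. Fix such a $\gamma$, and an adapted chart $z=y-\gamma(\tau)$ over a disc $D_0$.

Put $\Psi_\rho(\tau,w)=\rho^{-2}\Psi(\tau,\rho w)$ and $\Lambda_\rho=\rho^{-2m}\Lambda$. Describe another leaf $\tilde\gamma$ by $\zeta=(\tilde\gamma-\gamma)/\rho$. By Lemma \ref{normal}, a leaf that is close to $\gamma$ at one point stays in the chart over a small fixed disc.

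Let $\tau$ be typical and let $\rho\to0$. Then $\Psi_\rho(\tau,\cdot)$ converges in $C^1_{\rm loc}$ to a quadratic form $Q(\tau,\cdot)$. The distribution of $\zeta(\tau)$ under $\Lambda_\rho$ converges to $f(\tau)\,dw$, for some $f(\tau)>0$. Steps 1--3 prove the following claim.

\smallskip
$(*)$ \emph{If $\tau_*\in D_0$ is a limit of typical points at which $f\ge c>0$, then $\gamma$ is regular near $\tau_*$.}
\smallskip

\emph{Step 1: few leaves escape.} Write $D_\delta=D(\tau_*,\delta)$. For small $\delta$, $\tau_1\in D_{\delta/2}$ and small $\rho$, we show that
\begin{equation}\label{escape}
\Lambda_\rho\Big\{|\zeta(\tau_1)|<1,\ \sup_{D_{\delta/2}}|\zeta|>2\Big\}\le\frac{C}{|\log\delta|}.
\end{equation}
By Hadamard's inequality, $\Omega^m\wedge i\,dz_j\wedge d\bar z_j\le C\Psi_{\tau\bar\tau}\,dA\,dz$. Proposition \ref{leaves}(2) therefore gives
$$\int d\Lambda_\rho\int_{D_\delta\cap\{|\zeta|<3\}}|\zeta'|^2dA\le C\int_{|w|<3}\int_{D_\delta}(\Psi_\rho)_{\tau\bar\tau}\,dA\,dw\le\frac C{|\log\delta|}.$$
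The last step is Jensen's formula for the subharmonic functions $\Psi_\rho(\cdot,w)$, which are uniformly bounded on a fixed disc.

It remains to bound the inner integral on the left from below for each leaf in \eqref{escape}. Consider the circles about $\tau_*$ with radii between $\delta/2$ and $\delta$. If $|\zeta|>3/2$ on one of them, Lelong's area bound in the ball $B(\zeta(\tau_1),1/2)$ gives the lower bound $\pi/4$. Otherwise, by the maximum principle, every such circle contains an arc on which $|\zeta|$ runs from $3/2$ to $2$. Cauchy--Schwarz then gives the lower bound $(\log2)/8\pi$.

\emph{Step 2: Jacobi fields.} Take $\tau_1$ typical with $f(\tau_1)\ge c$. By \eqref{escape}, for small $\rho$ the values $\zeta(\tau_1)$ of the leaves with $|\zeta|\le2$ on $D_{\delta/2}$ are $\eta$-dense in the unit ball, where $\eta\to0$ as $\delta\to0$. Along these leaves, $\zeta$ and $p=\partial_w\Psi_\rho(\tau,\zeta)$ are bounded and holomorphic.

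Fix $\delta$ small and let $\rho\to0$. Montel's theorem gives $2m$ holomorphic pairs $(\zeta,p)$ on $D_{\delta/2}$ whose values $\zeta(\tau_1)$ are independent over $\mathbb R$. They satisfy $p=\partial_wQ(\tau,\zeta)$ at all typical $\tau$.

On their real span, the pairing in \eqref{pair} is constant, and it is nondegenerate at $\tau_1$. Also $|p|\le C|\zeta|$ on this span, at typical points and hence everywhere. It follows that evaluation of $\zeta$ is an isomorphism onto $\C^m$ at every $\tau\in D_{\delta/2}$.

The formula $Q(\tau,\zeta)=\re(p\cdot\zeta)$ now extends $Q$ smoothly to all of $D_{\delta/2}$. Its Hermitian part is positive definite by \eqref{pair}, and the fields $\zeta$ are Jacobi fields for it.

\emph{Step 3: uniformity.} The leaves used in Step 2 have $\Lambda_\rho$-measure bounded below and stay in $\{|w|\le2\}$. So $f\ge c'>0$ at every typical point of $D_{\delta/2}$.

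Let $\rho_i\to0$, $\tau_i\to\tau'\in D_{\delta/2}$ and $|w|<1$. Apply Step 1 at $\tau'$ with a small radius $\delta'$. After passing to a subsequence, we obtain leaves $\zeta_i$ at scale $\rho_i$ which converge near $\tau'$ to a Jacobi field $\zeta$ with $|\zeta(\tau')-w|\le\eta'$. Here $\eta'\to0$ as $\delta'\to0$.

The bounded harmonic functions $\Psi_{\rho_i}(\tau,\zeta_i(\tau))$ converge to $Q(\tau,\zeta(\tau))$ at typical points, hence locally uniformly. Since the $\Psi_\rho$ are locally uniformly Lipschitz in $w$,
$$\limsup|\Psi_{\rho_i}(\tau_i,w)-Q(\tau',w)|\le C\eta' .$$
Letting $\delta'\to0$ shows that $\Psi_\rho\to Q$ locally uniformly. This proves $(*)$.

\emph{Step 4: there are no singular points.} By $(*)$, the leaf $\gamma$ is regular near every typical point. Let $U$ be a component of the open set over which it is regular. Suppose that $\tau_*\in D\cap\partial U$, and center $D_0$ at $\tau_*$.

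Put $J=\det(Q_{i\bar j})$. By Lemma \ref{stab}, transport by Jacobi fields preserves $f\,dw$. By \eqref{pair}, it also preserves $J\,dw$. So $f/J$, which does not depend on the chart, takes a single positive value at the typical points of $U$. By $(*)$, $J$ must tend to $0$ at every point of $D_0\cap\partial U$.

The function $Q$ is plurisubharmonic, and hence so is its Hermitian part, which is its average over $w\mapsto e^{i\theta}w$. Thus $(Q_{i\bar j})$ is a negatively curved metric, and $\log J$ is subharmonic on $U\cap D_0$. Extended by $-\infty$, it is subharmonic on $D_0$. So $D_0\setminus U$ is a closed polar set, and $U$ contains arbitrarily small annuli surrounding $\tau_*$.

Take $\tau_1$ typical in such an annulus. By Lemma \ref{stab} and the maximum principle, for small $\rho$ all leaves with $|\zeta(\tau_1)|<1$ satisfy $|\zeta|\le C$ on a disc about $\tau_*$. Hence $f$ is bounded below at the typical points of that disc. Now $(*)$ gives $\tau_*\in U$, a contradiction.
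\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
Apply Propositions \ref{leaves} and \ref{aereg} to $D(t_1,2\delta)$, and choose a $\sigma$-compact set of regular leaves of full measure. The union of their graphs is a Borel set. For $|t-t_1|\le\delta$ we have $r\ge\delta$ on its slice at $t$, and the complement of that slice has $\mu_t$-measure at most $2\delta\,\mathfrak n([t_1-2\delta,t_1+2\delta])$. Letting $\delta\to0$ shows that $\mu_{t_1}$-almost every point is regular. Integrating in $t$ and summing over a grid of centers $t_1$ with spacing $\delta$ gives the bound $C_K\delta^2$.

Every loop in a maximal leaf based at $(t,x)$ is obtained by continuation along a finite chain of discs with rational centers and radii. Fix such a chain. Let $S$ be the set of regular $x$ whose leaf continues regularly along the chain and returns to $x$.

If $x\in S$ is a point of outer density one, then every vector $w$ is a limit of $(x_i-x)/\rho_i$ with $x_i\in S$ and $\rho_i\to0$. By Lemma \ref{stab}, the Jacobi field starting at $w$ returns to $w$. Almost every point of $S$ has outer density one, and there are only countably many chains.
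\end{proof}

\section{Fock spaces along a leaf}\label{fock}

\subsection{Admissible points}
Fix $t_0\in(0,1)$, and a conformal map $\sigma$ of $\Sigma$ onto the unit disc with $\sigma(t_0)=0$. Let $\theta(|\sigma|)$ be a smooth decreasing cutoff, equal to $1$ near $0$ and supported in an open set $\Sigma'\Subset\Sigma$. Then
$$dP=-\theta'(|\sigma|)\,d|\sigma|\,\frac{d\arg\sigma}{2\pi}$$
is a probability measure. We can make $\int t(1-t)\,dP$ as small as we like by concentrating $\theta'$ near $1$.

Let $g=(r\log(e/r))^{-1}$, and let $K\subset(0,1)$ be a compact interval containing $\re\Sigma'$. By Lemma \ref{reg}, there are open sets $O_i\supset\{r<2^{-i}\}$ in $K\times M$ of measure at most $C4^{-i}$. Hence $g^2$ has the lower semicontinuous majorant $\Gamma=C+C\sum_{i\ge1}4^ii^{-2}1_{O_i}$, which is integrable for $d\mu_t\,dt$. Choose continuous functions $0\le\Gamma_n\uparrow\Gamma$.

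For $x\in M$, using any frame at $x$, define
$$u_x(\tau)=\frac{\sum_j\overline{s_j(t_0)(x)}\,s_j(\tau)}{(\sum_j|s_j(t_0)(x)|^2)^{1/2}},$$
and define $u_x^*(\tau)$ by $G_t(\cdot,u_x^*(\tau))=H_t(\cdot,u_x(\tau))$. Then $H_t(u_x)=1$ and $G_t(u_x^*)\le1$. Put
\begin{align*}
A_k(x)&=\int\big(G_t(u_x(\tau))-1\big)\,dP\ \ge0,\\
A_k'(x)&=\int_{\Sigma'}\Big(\frac{G_t(u_x(\tau))}{|\tau-t_0|^{3/2}}+\frac{1}{|\tau-t_0|^{1/2}}\int_M\Gamma_{n(k)}\,|u_x^*(\tau)|^2_{h_t^k}\,d\nu_t\Big)dA .
\end{align*}

\begin{lemma}\label{mean}
If $n(k)\to\infty$ slowly enough, then
$$\limsup\int A_k\,\beta_k\,d\mu_{t_0}\le C\int t(1-t)\,dP,\qquad \limsup\int A_k'\,\beta_k\,d\mu_{t_0}<\infty .$$
Here $\beta_k=\beta_k(t_0,\cdot)$, and $C$ does not depend on $P$.
\end{lemma}

\begin{proof}
We have $|H_{t_0}(s,u_x(t_0))|^2=k^{-m}\beta_k^{-1}|s|^2_{h_{t_0}^k}(x)$, and the map $s_j(t_0)\mapsto s_j(\tau)$ is unitary. So the first inequality of Proposition \ref{comp}(1) gives, for every Hermitian form $q\ge0$,
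$$\int q(u_x(\tau))\,\beta_k\,d\mu_{t_0}(x)\le k^{-m}\tr_{H_t}q .$$
For $q=G_t-H_t$, the right side is
$$\int\beta_k(t,\cdot)\,d\nu_t-k^{-m}N_k\le Ct(1-t)+C/k .$$
This handles $A_k$ and the first term of $A_k'$.

Next let $k_y$ represent evaluation at $y$ for $G_t$, in a unit frame. Then $|u_x^*|_{h_t^k}(y)=|H_t(k_y,u_x)|$ and $H_t(k_y)\le G_t(k_y)=k^mB_k(t,y)$. Hence
$$\int|u_x^*(\tau)|^2_{h_t^k}(y)\,\beta_k\,d\mu_{t_0}(x)\le B_k(t,y).$$
By Proposition \ref{comp}(4), for fixed $n$ the second term of $A_k'$ contributes in the limit at most $\int_{\Sigma'}|\tau-t_0|^{-1/2}\int_M\Gamma\,d\mu_t\,dA$. This is finite, as one sees by integrating first in $\operatorname{Im}\tau$.
\end{proof}

Call $x$ \emph{$\eps$-admissible} for a sequence of values of $k$ if $(t_0,x)$ is regular with trivial holonomy and, along the sequence,
$$\beta_k(t_0,x)\to\beta>0,\qquad A_k(x)\le\eps,\qquad A_k'(x)=O(1).$$
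We have the following selection principle.

\smallskip
(S) \emph{Suppose that $\mu_{t_0}(S_k)\ge\eta>0$ along a sequence, and let $\eps>0$. For a suitable $P$, there are a subsequence and an $\eps$-admissible point for it which lies in all the corresponding $S_k$.}
\smallskip

Indeed, by Proposition \ref{comp}(2),(4) there is $c>0$ with $\mu_{t_0}\{\beta_k<c\}<\eta/4$ for large $k$. By Lemma \ref{mean}, for suitable $P$ and $C$, the subset of $S_k$ where $\beta_k\ge c$, $A_k\le\eps$ and $A_k'\le C$ has measure at least $\eta/2$. The points lying in infinitely many of these subsets form a set of positive measure, and Lemma \ref{reg} applies.

\subsection{The limit bundle}
Let $x$ be $\eps$-admissible. Let $\ccal$ be its maximal leaf, and $\ccal'$ the part of $\ccal$ over $\Sigma'$. Cover $\ccal'$ by countably many adapted charts over small discs, in each of which $Q\ge c|z|^2$. In each chart, rescale sections by
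$$\hat s(\tau,w)=k^{-m/2}s(\tau,w/\sqrt k).$$
The Fock space at $c\in\ccal'$ consists of the entire functions $F$ with
$$\|F\|_c^2=\int|F|^2e^{-Q}\,n(c)\,dw<\infty,$$
where $n(c)$ is the density of $\nu_t$ at $z=0$.

Two adapted charts are related by $\tilde z=T(\tau)z+O(|z|^2)$ and by a change of frame $\exp(i\vartheta+q_\tau(z)+O(|z|^3))$. Here $\vartheta$ is real and locally constant, and $q_\tau$ is a quadratic form, holomorphic in $(\tau,z)$. Pass to a subsequence along which all the $e^{ik\vartheta}$ converge. The rule
\begin{equation}\label{trans}
\tilde F(\tau,Tw)=(\lim e^{ik\vartheta})\,e^{q_\tau(w)}F(\tau,w)
\end{equation}
then glues the Fock spaces isometrically into a bundle. A holomorphic section is a compatible family of holomorphic functions $F(\tau,w)$.

Since $\beta_k$ is bounded, the holomorphic functions $\hat u_x$ are locally bounded. The functions $\hat u_x^*$ are holomorphic in $w$ and locally bounded too. Along a subsequence, $\hat u_x\to f$ locally uniformly and $\hat u_x^*\to b$ weakly in $L^2_{\rm loc}$. Both limits obey \eqref{trans}.

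Write $\sum_\tau$ for the sum over the points of $\ccal$ above $\tau$. Disjoint compact pieces of $\ccal$ have disjoint tubes of radius $R/\sqrt k$ when $k$ is large. So lower semicontinuity of norms gives
\begin{gather}
\int\sum\nolimits_\tau\|f\|^2\,dP\le1+\eps,\qquad \int_{\ccal'}|\tau-t_0|^{-3/2}\|f\|^2dA<\infty,\label{fb}\\
\sum\nolimits_\tau\|b\|^2\le1\ \text{ a.e.},\qquad \int_{\ccal'}|\tau-t_0|^{-1/2}g^2\|b\|^2dA<\infty.\label{bb}
\end{gather}
Below, values at $(t_0,w)$ refer to one fixed chart at $x$, whose frame is also used to define $u_x$. From that definition,
\begin{equation}\label{jet}
f(t_0,0)=\beta^{1/2},\qquad \partial_wf(t_0,0)=\beta^{-1/2}\lim k^{-1/2}\partial_z\beta_k(t_0,x).
\end{equation}

\subsection{The Cauchy formula}

\begin{prop}\label{cauchy}
If $F$ is a holomorphic section with $\int_{\ccal'}|\tau-t_0|^{-3/2}\|F\|^2dA<\infty$, then
$$|F(t_0,0)|^2\le\beta\int\sum\nolimits_\tau\|F\|^2\,dP .$$
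\end{prop}

\begin{proof}
\emph{Step 1: local extension.} Work in one chart, over a small disc $D$. Let $\chi_R(w)=\chi(w/R)$ be a cutoff, equal to $1$ for $|w|\le R$ and to $0$ for $|w|\ge2R$. Let $F_k$ be the smooth section of $L^k$ over $D\times M$ with $\hat F_k=\chi_RF$. We claim that there are holomorphic sections $S_k$ over $D\times M$ with
\begin{equation}\label{ext}
\limsup_k\int_DG_t(S_k-F_k)\,dA\le\eps_R:=C\int_D\int_{|w|\ge R}|F|^2e^{-Q},
\end{equation}
where $C$ is independent of $R$.

View these sections as $(m+1,0)$-forms with values in $L^k\otimes K_M^{-1}$. The weight is $(k-a)\Psi$ plus a fixed strictly plurisubharmonic weight. Choose $\eta\le\frac12$ with $Q<1/(2\eta)$ on $|w|\le2R$. On the tube $\{kQ(\tau,z)<3/\eta\}$ we have $(k-a)\Psi=kQ+o(1)$. There we replace $(k-a)\Psi$ by
$$\max\{(k-a)\Psi,\ (1-\eta)kQ+1\}.$$
For large $k$ this changes the weight by at most $2$, and not at all where $kQ\ge2/\eta$. The new weight is plurisubharmonic, and it equals $(1-\eta)kQ+1$ near the support of $F_k$.

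By \eqref{pair}, the Levi form of $Q$ vanishes along Jacobi fields. So it dominates $c|dw-\zeta'd\tau|^2$, where $\zeta$ is the Jacobi field through $(\tau,w)$, and $|\zeta'|\le C|w|$. The squared length of $\bar\partial\chi_R$ with respect to the new curvature is therefore at most $C(1+R^2)/R^2\le C$.

The H\"ormander--Demailly theorem \cite{De} applies on the weakly pseudoconvex K\"ahler manifold $D\times M$. It solves $\bar\partial e=\bar\partial F_k$ with the $L^2$ norm of $e$ bounded by the $L^2$ norm of $\bar\partial F_k$ measured with respect to the curvature. Then $S_k=F_k-e$ satisfies \eqref{ext}.

\emph{Step 2: the function $h=\langle F,b\rangle$ is holomorphic on $\ccal'$.} The functions
$$H_t(S_k(\tau),u_x(\tau))=G_t(S_k(\tau),u_x^*(\tau))$$
are holomorphic and bounded in $L^2(D)$. By \eqref{ext}, any subsequential limit $h_R$ is within $\eps_R^{1/2}$ of $\langle\chi_RF,b\rangle$ in $L^2(D)$. So $h_R\to h$ as $R\to\infty$, and $h$ is holomorphic.

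If $t_0\in D$, the value of the displayed function at $t_0$ is $\beta_k(t_0,x)^{-1/2}\hat S_k(t_0,0)$, computed in the chart at $x$. Apply \eqref{ext} and the submean inequality on a fixed neighborhood of $(t_0,0)$ in that chart. If our disc $D$ passes through a different point $c$ above $t_0$, then $F_k$ vanishes on this neighborhood for large $k$. We obtain
\begin{equation}\label{values}
h(x)=\beta^{-1/2}F(t_0,0),\qquad h(c)=0\ \text{ for all $c\ne x$ above $t_0$}.
\end{equation}

\emph{Step 3: cutting off the singularities.} The function $r$ is $1$-Lipschitz on $\ccal$ for $|d\tau|$. So $\log\log(e/r)$ is bounded along any path of finite length for the metric $g|d\tau|$. Such a path also has finite Euclidean length, since $g\ge1$. It therefore ends inside a disc of $\ccal$. Thus $g|d\tau|$ is complete, and there are compactly supported Lipschitz functions $0\le\chi_n\uparrow1$ on $\ccal$ with $|\nabla\chi_n|\le g/n$.

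By \eqref{values}, the Cauchy--Pompeiu formula on $\ccal'$ in the coordinate $\sigma$ reads
$$\chi_n(x)h(x)=\int\sum\nolimits_\tau\chi_nh\,dP-\frac1\pi\int_{\ccal'}\frac{\theta\,h\,\partial_{\bar\sigma}\chi_n}{\sigma}\,dA(\sigma).$$
The last term is bounded by
$$\frac Cn\Big(\int_{\ccal'}\frac{\|F\|^2\,dA}{|\tau-t_0|^{3/2}}\Big)^{1/2}\Big(\int_{\ccal'}\frac{g^2\|b\|^2\,dA}{|\tau-t_0|^{1/2}}\Big)^{1/2},$$
which tends to zero by \eqref{bb}. Hence $h(x)=\int\sum_\tau\langle F,b\rangle\,dP$. Cauchy--Schwarz, \eqref{bb} and \eqref{values} finish the proof.
\end{proof}

\section{Convergence of Bergman geodesics}

\begin{proof}[Proof of Lemma \ref{flat}]
Write $t_0$ for the given time. We first show that $d_k=k^{-1/2}|\nabla_x\beta_k(t_0,\cdot)|$ tends to zero in $\mu_{t_0}$-measure. If not, then for some $\eta>0$ the sets $S_k=\{d_k\ge\eta\}$ have measure at least $\eta$ along a sequence. Given a small $\eps$, choose $x$ by (S) and construct $f$ as in Section \ref{fock}.

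Let $(\zeta,p)$ be a Jacobi field on $\ccal$. It is single valued, because the holonomy is trivial. Put
$$(Wf)(\tau,w)=f(\tau,w-\zeta)\exp\big(p\cdot w-\tfrac12p\cdot\zeta\big).$$
Under a change of chart, $\tilde\zeta=T\zeta$ and $\tilde p\cdot Tw=(p+\partial q_\tau(\zeta))\cdot w$. It follows that $Wf$ obeys \eqref{trans}, so it is a holomorphic section. The identity
$$Q(w-\zeta)=Q(w)-2\re(p\cdot w)+\re(p\cdot\zeta)$$
shows that $\|Wf\|=\|f\|$ at every point.

Apply Proposition \ref{cauchy} to $Wf$ and use \eqref{fb}. Since the value of $\zeta$ at $x$ is arbitrary,
$$|f(t_0,w)|^2\le(1+\eps)\,\beta\,e^{Q(t_0,w)}\qquad\text{for all }w\in\C^m .$$
We may take the chart at $x$ to be $\omega_0$-orthonormal, with $Q(t_0,\cdot)$ Hermitian. Then $Q(t_0,w)\le C|w|^2$ with $C$ independent of $x$. So $|f(t_0,w)|\le(1+C\eps)\beta^{1/2}$ for $|w|\le\sqrt\eps$, while $f(t_0,0)=\beta^{1/2}$. The Schwarz--Pick lemma gives $|\partial_wf(t_0,0)|\le C(\eps\beta)^{1/2}$. By \eqref{jet}, $\eta\le C\sqrt\eps$, which is false for small $\eps$.

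The $d_k$ are uniformly bounded by Proposition \ref{comp}(3). Let $Z$ be the part of $\{\kappa_{t_0}>0\}$ in a relatively compact coordinate ball. Then $d_k\to0$ in $L^1(Z)$ for Lebesgue measure. By continuity of translations in $L^1$, applied to $1_Z$,
$$\int_Z\int_{|w|<R}d_k(x+w/\sqrt k)\,dw\,dx\to0\qquad\text{for every }R .$$
Along a subsequence, for almost every $x\in Z$, the inner integrals tend to zero for all $R$. The functions $w\mapsto\beta_k(t_0,x+w/\sqrt k)$ are then uniformly Lipschitz, and their gradients tend to zero in $L^1_{\rm loc}$. So their oscillations on bounded sets tend to zero.

Finally, Proposition \ref{comp}(2),(4) gives $\liminf\beta_k\ge\kappa_{t_0}$ almost everywhere, along a further subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Boundedness in measure of $k(\phi_k-\phi)=\log\beta_k$ follows from Proposition \ref{comp}(2),(4). At a regular point $(t,x)$ we have, in an adapted chart,
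$$\Psi(\tau,z)=Q(t,z)+o(|z|^2+|\tau-t|^2).$$
This is the required Taylor expansion.

Take a subsequence and a regular point $x$ as in Lemma \ref{flat}. Put $\mathcal K_k(\tau,w)=\sum_j|\hat s_j(\tau,w)|^2$, so that
$$\phi_k-\phi=k^{-1}\log\mathcal K_k(\tau,\sqrt k\,z)-\Psi(\tau,z).$$
The function $\mathcal K_k$ is the squared norm of a holomorphic vector, and $\mathcal K_k\le2e^{C|w|^2}$. So all its derivatives in $(\tau,w)$ are locally bounded, uniformly in $k$. By Lemma \ref{flat},
$$\mathcal K_k(t,w)-\beta_k(t,x)e^{Q(t,w)}\to0$$
locally uniformly, hence with all $w$-derivatives. Also $\beta_k(t,x)$ is bounded below.

It follows that, at $(t,0)$, the first derivatives of $\phi_k-\phi$ are $O(1/k)$ in $\tau$ and $o(k^{-1/2})$ in $z$. The real second derivatives of types $\tau\tau$, $\tau z$ and $zz$ are $O(1/k)$, $O(k^{-1/2})$ and $o(1)$ respectively. Thus every sequence has a subsequence along which the two asserted limits hold $\mu_t$-almost everywhere. This is convergence in measure.

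In particular, $\mu_{k,t}/\mu_0\to\mu_t/\mu_0$ in measure on the set where the limit is positive. Hence $\int(\mu_t-\mu_{k,t})_+\to0$. The two measures have the same mass, so they converge in total variation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Suppose that $\beta_k(t,\cdot)$ is not Cauchy in measure on $S$. Then there are $\eta>0$ and sequences $k_i,k_i'\to\infty$ with $\beta_{k_i'}\ge\beta_{k_i}+\eta$ on subsets of $S$ of measure at least $\eta$. Let $\eps<\eta$. The proof of (S) gives a point $x\in S$ that is $\eps$-admissible for subsequences of both sequences, with limits $\beta'\ge\beta+\eta$.

Its maximal leaf is simply connected, so the frames can be chosen with all $e^{i\vartheta}=1$ in \eqref{trans}. The two sequences then define the same bundle. Apply Proposition \ref{cauchy} for the first sequence to the section $f$ of the second. This gives $\beta'\le(1+\eps)\beta\le\beta+\eps$, a contradiction.

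So $\beta_k$ converges in measure on $S$. Its limit is at least $\kappa_t$, and $a_1$ is the logarithm of this limit.
\end{proof}

\section{Convergence of the K-energy}

It remains to exclude concentration of entropy on the set where $\beta_k$ is very small. The cases $t=0,1$ follow from \eqref{tyz}. Fix $t\in(0,1)$ and drop it from the notation, writing $\phi,\phi_k,\mu,\mu_k,\nu,\varrho,\kappa,G$.

\subsection{A lower bound for quantized functionals}

\begin{lemma}\label{gamma}
Let $\fcal=\frac12\Ent+\jcal^\alpha+\mathrm{const}$, and let $\fcal_k$ be functionals that are convex along geodesics with endpoints in $\hcal$. Suppose that, for each $\psi\in\hcal$, we have $\fcal_k(\psi)\to\fcal(\psi)$, and that the initial slope of $\fcal_k$ along any such geodesic from $\psi$ is $d\fcal_\psi(\dot\psi)+o(1)\|\dot\psi\|_\infty$, where $o(1)$ depends only on $\psi$. Then
$$\liminf\fcal_k(\psi_k)\ge\fcal(\phi)$$
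whenever $\psi_k\in\hcal$ and $\psi_k\to\phi$ uniformly.
\end{lemma}

\begin{proof}
Choose $A>0$ with $A\omega_0\ge\alpha$, and let $\ell$ be large. Put $\chi=(1-A/\ell)\psi_i$, with $i$ sufficiently large depending on $\ell$. Then $\alpha'=\ell\omega_\chi-\alpha\ge0$, $\|\chi-\phi\|_\infty\le C/\ell$ and $I(\chi,\phi)\le C/\ell^2$.

We regularize as in \cite{Be2}. By the Aubin--Yau theorem there is $\psi_*\in\hcal$ with $\mu_{\psi_*}=e^{2\ell(\psi_*-\chi)}\mu_0$. This is a critical point of
$$\fcal+\jcal^{\alpha'}=\tfrac12\Ent+\ell\jcal^{\omega_\chi}+\mathrm{const}.$$
The geodesic from $\psi_*$ to $\psi_k$ has speed at most $\|\psi_k-\psi_*\|_\infty$. Along it, $\fcal_k+\jcal^{\alpha'}$ is convex with initial slope $o(1)$. Using \eqref{IJ}, we get
$$\liminf_k\fcal_k(\psi_k)-\fcal(\phi)\ge\tfrac12\big(\Ent(\psi_*)-\Ent(\phi)\big)+\frac{\ell\,I(\chi,\psi_*)}{m+1}-\frac C\ell .$$

Suppose that the left side is negative. Since $\Ent\ge0$, it follows that $I(\chi,\psi_*)\to0$ as $\ell\to\infty$. For smooth $f$, integration by parts and Cauchy--Schwarz give $|\int f(d\mu_\chi-d\mu_{\psi_*})|\le C_fI(\chi,\psi_*)^{1/2}$. So $\mu_{\psi_*}\to\mu$ weakly. By lower semicontinuity of entropy, the right side then has nonnegative lower limit. This is a contradiction.
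\end{proof}

For a potential $\psi$ and a measure $\nu'$, put
$$D_k(\psi,\nu')=-\frac1{N_k}\log\det\Big(\int(s_i,s_j)_{h_0^k}\,e^{-k\psi}d\nu'\Big)-kE(\psi).$$
Differentiating and using \eqref{tyz} shows that, for smooth data,
$$D_k(\psi,\nu')\to-\tfrac12\mcal(\psi)+\avg\log\frac{\mu_\psi}{\nu'}\,d\mu_\psi ,$$
and that the densities of the differentials converge uniformly. Both sides vanish at $(0,\mu_0)$.

The formula for the differential also gives the initial slope along a $C^{1,1}$ geodesic $\psi_s$. Indeed $(\psi_s-\psi)/s$ converges uniformly, and in the variation of $\mu_{\psi_s}$ one moves $dd^c$ onto the smooth factor.

We apply Lemma \ref{gamma} twice. The functionals $-D_k(\psi,\mu_\psi)$ are convex by (N), and their limit is $\frac12\mcal$. The functionals $D_k(\psi,e^{a\psi}\varrho)+aE(\psi)$ are convex by (P), and their limit is $\frac12\mcal+\jcal^{a\omega_0-dd^c\log\varrho}+\mathrm{const}$. The latter functionals are continuous under uniform convergence for each $k$, so the lemma also bounds their values at $\phi$ itself. Adding the two bounds gives
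\begin{equation}\label{two}
\liminf\big(D_k(\phi,\nu)-D_k(\phi_k,\mu_k)\big)\ge\avg\log\kappa\,d\mu .
\end{equation}

\subsection{Proof of Theorem \ref{energy}}
Define a positive operator $X_k$ on $\Hk$ by $G(X_ks,s)=\int|s|^2_{h_t^k}\beta_k^{-1}d\mu_k$. Then
\begin{equation}\label{diff}
D_k(\phi,\nu)-D_k(\phi_k,\mu_k)=N_k^{-1}\log\det X_k+k\big(E(\phi_k)-E(\phi)\big).
\end{equation}
Fix $\eps>0$ and put $c_k=(\beta_k+\eps)/(\kappa+\eps)$. Let $T_k$ be the Toeplitz operator for $G$ with symbol $c_k$. The inequality $\log y\le y-1$ and Jensen's inequality give
$$\log\det X_k\le\tr(X_kT_k)-N_k-\log\det T_k,\qquad \log\det T_k\ge k^m\int\log c_k\;B_k\,d\nu .$$
Let $e_x$ be the $G$-normalized reproducing kernel at $x$. Then
$$\tr(X_kT_k)=k^m\int\frac{B_k}{\beta_k}\,\tilde c_k\,d\mu_k,\qquad \tilde c_k(x)=\int c_k\,|e_x|^2_{h_t^k}\,d\nu .$$

We claim that $\tilde c_k-c_k\to0$ in $\mu$-measure. Along a subsequence, $\mu$-almost every $x$ is a regular point and a Lebesgue point of $\kappa$, satisfies Lemma \ref{flat}, and has $B_k(x)\to\kappa(x)$. Any limit of $\hat e_x$ has Fock norm at most one and squared modulus $\kappa(x)$ at the origin. Since $\kappa(x)$ is the squared norm of evaluation at the origin, the Fock norm equals one. So the rescaled probability measures $|e_x|^2d\nu$ are tight. Their densities are bounded, and the claim follows.

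Now use $B_k\le\beta_k$ and the convergence $\mu_k\to\mu$ in total variation:
$$\frac{\tr(X_kT_k)}{N_k}\le\avg\frac{B_k+\eps}{\kappa+\eps}\,d\mu+o(1)=1+o(1).$$
Hence $N_k^{-1}\log\det X_k\le-\avg\log c_k\,d\mu+o(1)$. Combine this with \eqref{two}, \eqref{diff} and the bound $\int\log(1+\eps/\kappa)\,d\mu\le\eps\,\nu(M)$. We obtain
\begin{equation}\label{key}
k\big(E(\phi_k)-E(\phi)\big)\ge\avg\log(\beta_k+\eps)\,d\mu-C\eps-o(1).
\end{equation}

The left side is the mean of the $m+1$ numbers
$$y_i=\frac1{m!\,v}\int\log\beta_k\ \omega_{k,t}^i\wedge\omega_t^{m-i},\qquad 0\le i\le m .$$
Integration by parts shows that $y_i$ decreases in $i$. So every $y_i$ is at most $\avg\log(\beta_k+\eps)\,d\mu$. By \eqref{key}, $y_m$ is within $(m+1)C\eps+o(1)$ of this upper bound. In the bound we may replace $\mu$ by $\mu_k$, at a cost of $o(1)$. Therefore
\begin{equation}\label{tail}
\limsup_k\int\log(1+\eps/\beta_k)\,d\mu_k\le C'\eps ,
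\end{equation}
with $C'$ independent of $\eps$.

By Proposition \ref{comp}(3), the density $J_k=\mu_k/\mu_0$ satisfies $\log J_k\le C_\eps+m\log(1+\eps/\beta_k)$. So
$$v\Ent(\phi_k)\le\int J_k\min(\log J_k,C_\eps)\,d\mu_0+m\int\log(1+\eps/\beta_k)\,d\mu_k .$$
Since $J_k\to\mu/\mu_0$ in $L^1$, the first term has limit at most $v\Ent(\phi)$. Using \eqref{tail} and letting $\eps\to0$, we get $\limsup\Ent(\phi_k)\le\Ent(\phi)$. Lower semicontinuity gives the opposite inequality. The remaining part of $\mcal$ is continuous under uniform convergence, so $\mcal(\phi_k)\to\mcal(\phi)$. \qed

\end{document}
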